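\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\title[Bronshtein's conjecture]
{Bronshtein's conjecture on almost periodic solutions holds exactly in dimensions at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In this paper we settle I. U. Bronshtein's conjecture (1975) that a dissipative and uniformly stable Bohr almost periodic equation $x'=f(t,x)$ in $\R^n$ has an almost periodic solution. The conjecture was known for $n\le 3$ and for monotone systems. We show that it is true for $n\le 7$, with no monotonicity or smoothness assumption, and false for every $n\ge 8$. The counterexamples are smooth and quasi-periodic with two frequencies, and they do not even have almost automorphic or Levitan almost periodic solutions. The positive part rests on a fixed point theorem of independent interest: every continuous action of a compact connected group on a compact absolute retract in $\R^7$ has a fixed point.
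\end{abstract}

\maketitle

\section{Introduction}\label{S1}

A classical problem in the theory of oscillations is to decide which stability properties force the equation
\begin{equation}\label{eq1}
x'=f(t,x),\qquad x\in\R^n,
\end{equation}
to have a Bohr almost periodic solution, when $f$ is Bohr almost periodic in $t$ uniformly with respect to (w.r.t.) $x$ on compact sets. See \cite[ChIV]{Bro}, \cite[ChVII]{LZ}, \cite{SS,SY} and the references given there.

As usual, $H(f)$ denotes the closure of the set of time translates of $f$ in the compact-open topology. We call $f$ {\em positively regular} if for all $g\in H(f)$ and $u\in\R^n$ the problem $x'=g(t,x)$, $x(0)=u$ has exactly one forward solution $\varphi(t,u,g)$, and this solution exists for all $t\ge0$. Equation \eqref{eq1} is {\em dissipative} if all its solutions eventually stay in one and the same ball. It is {\em uniformly positively stable} if the maps $\varphi(t,\cdot,g)$, $t\ge 0$, $g\in H(f)$, are equicontinuous on compact sets.

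A. M. Fink and P. O. Frederickson \cite{FF} showed that dissipativity alone does not give an almost periodic solution, even for $n=1$.

V. V. Zhikov \cite{Zhi69} (see \cite[ChVII]{LZ}) studied uniformly positively stable equations. His results give an almost periodic solution of a dissipative equation of this kind when $n\le 3$. In \cite{Zhi73} he treated, in any dimension, equations whose solution maps are nonexpansive in a strictly convex norm.

I. U. Bronshtein \cite[ChIV, p.273]{Bro} then made the following conjecture, which we take in the form recorded in \cite{Che}.

\smallskip
\noindent\textbf{Bronshtein's conjecture.} {\em Every dissipative and uniformly positively stable almost periodic equation \eqref{eq1} has a Bohr almost periodic solution.}
\smallskip

Later progress used an order structure; see W. Shen and Y. Yi \cite{SY}, J. Jiang and X.-Q. Zhao \cite{JZ}, and S. Novo {\it et al} \cite{NOS}. D. Cheban and Z. Liu \cite{CL} proved that a monotone system whose solutions are bounded and uniformly stable has a solution with the same character of recurrence as $f$. D. Cheban \cite{Che} deduced from this that the conjecture holds for monotone systems. To our knowledge, the general case has remained open for every $n\ge4$.

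Our goal is to find out what happens without monotonicity. We prove (Theorems \ref{thODE} and \ref{thEx}) that
\begin{center}
{\em Bronshtein's conjecture is true in $\R^n$ if and only if $n\le 7$.}
\end{center}
For $n\ge 8$ the conjecture fails even if one asks only for an almost automorphic or Levitan almost periodic solution of some equation in the hull. In particular, monotonicity cannot be removed from the existence theorems of \cite{CL,Che}.

The problem is governed by a compact connected group which acts on a fiber of the attractor. This point of view goes back to Zhikov and Bronshtein. P. Conner and D. Montgomery \cite{CM} found that $SO(3)$ can act on a Euclidean space without fixed points, and R. Oliver \cite{Oli79} constructed such a smooth action on the closed $8$-dimensional ball. Our counterexample is built on Oliver's action. Most of the work is in the opposite direction. There the fiber is only an absolute retract, the action is only continuous and is not defined on the ambient space, and the group need not be a Lie group. So results on smooth actions do not apply.

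The material is arranged in the following way.

In Section \ref{S2} we fix the terminology for cocycles and record a continuity property of their invariant sets.

In Section \ref{S3} we describe the group acting on a fiber of the attractor, and we show that a fixed point of its identity component yields almost periodic motions (Theorem \ref{thAP}).

Section \ref{S4} deals with compact sets which are acyclic and locally acyclic modulo $2$. Its main result, Theorem \ref{thS3}, gives a fixed point for the product of the symmetric group $S_3$ with any compact connected abelian group.

Section \ref{S5} contains the central results, Theorems \ref{thFix} and \ref{thMain}. The number $7$ comes from an obstruction of Borsuk--Ulam type (Lemma \ref{lTriod}).

In Section \ref{S6} we apply these results to differential equations and construct the counterexamples.

\section{Uniformly stable cocycles: some general properties}\label{S2}

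Let $E$ be a closed convex subset of a Banach space with norm $|\cdot|$. Let $(Y,\R,\sigma)$ be a minimal Bohr almost periodic (that is, equicontinuous) dynamical system on a compact metric space $(Y,\rho)$.

\begin{definition}\rm
A {\em cocycle} on $E$ over $Y$ is a continuous map $\varphi:\R_+\times E\times Y\to E$ such that $\varphi(0,u,y)=u$ and $\varphi(t+\tau,u,y)=\varphi(t,\varphi(\tau,u,y),\sigma(\tau,y))$. An {\em entire trajectory over $y$} is a continuous map $\nu:\R\to E$ with $\nu(t+\tau)=\varphi(t,\nu(\tau),\sigma(\tau,y))$ for all $t\ge0$ and $\tau\in\R$.
\end{definition}

We write $\pi=(\varphi,\sigma)$ for the skew-product system on $E\times Y$, and $\omega(u,y)$ for its $\omega$-limit sets. A set $M\subseteq E\times Y$ is {\em invariant} if $\pi(t,M)=M$ for all $t\ge0$. Its fibers are $M_y:=\{u:(u,y)\in M\}$.

We will work under two assumptions.
\begin{enumerate}
\item[(C1)] There are a compact set $K\subseteq E$ and a point $y_0\in Y$ such that, for every $u\in E$, $\operatorname{dist}(\varphi(t,u,y_0),K)\to0$ as $t\to+\infty$.
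\item[(C2)] For every compact $K'\subseteq E$ and $\varepsilon>0$ there is $\delta>0$ such that $u,v\in K'$ and $|u-v|<\delta$ imply $|\varphi(t,u,y)-\varphi(t,v,y)|<\varepsilon$ for all $t\ge0$ and $y\in Y$.
\end{enumerate}

Passing to the closed convex hull, we take $K$ convex. Denote by $J$ the set of all $(u,y)$ for which there is an entire trajectory $\nu:\R\to K$ over $y$ with $\nu(0)=u$. The set $J$ is invariant, it is compact by a diagonal argument, and it contains the nonempty set $\omega(u,y_0)$ for every $u\in E$. If $\varphi$ has a compact global attractor (Levinson center), then $J$ is contained in it.

The next lemma is known (cf. \cite{NOS}). We include a short proof.

\begin{lemma}\label{lCont}
Assume (C2), and let $M\subseteq K\times Y$ be nonempty, compact and invariant. Then all fibers $M_y$ are nonempty, and $y\mapsto M_y$ is continuous in the Hausdorff metric.
\end{lemma}

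\begin{proof}
The fibers are nonempty because $Y$ is minimal. The map $y\mapsto M_y$ is upper semicontinuous, so it has a point of continuity. Let $o(y)$ be its oscillation at $y$. Given $\varepsilon>0$, take $\delta$ from (C2) for $K$. The set $U:=\{y:o(y)<\delta\}$ is open and nonempty.

Fix $y\in U$ and $t\ge0$. We have $M_{\sigma(t,y')}=\varphi(t,M_{y'},y')$, and $\varphi(t,\cdot,y')\to\varphi(t,\cdot,y)$ uniformly on $K$ as $y'\to y$. Hence $o(\sigma(t,y))\le\varepsilon$. By minimality the sets $\sigma(t,U)$, $t\ge0$, cover $Y$. So $o\le\varepsilon$ everywhere.
\end{proof}

\section{Structure of the attractor}\label{S3}

Throughout this section (C1)--(C2) hold and $X:=J_{y_0}$. The arguments follow the classical lines of \cite{Zhi69,Bro,LZ,SS}; we give them in the form needed below.

Let $\mathcal E$ be the set of all uniform limits on $K$ of sequences $\varphi(t_k,\cdot,y_0)$ with $t_k\to+\infty$ and $\sigma(t_k,y_0)\to y_0$.

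\begin{theorem}\label{thGroup}
The following statements hold:
\begin{enumerate}
\item some $e\in\mathcal E$ is a retraction of $K$ onto $X$, so that $X$ is a compact absolute retract;
\item $G:=\{\xi|_X:\xi\in\mathcal E\}$ is a compact group of homeomorphisms of $X$ in the uniform topology;
\item for $u\in X$, the fiber of $\omega(u,y_0)$ over $y_0$ is the orbit $Gu$.
\end{enumerate}
\end{theorem}

\begin{proof}
By (C1), (C2) and the Arzel\`a--Ascoli theorem, $\mathcal E$ is nonempty and compact. Its elements map $K$ into $X$. If $\eta=\lim\varphi(\tau_j,\cdot,y_0)\in\mathcal E$, then $\varphi(t+\tau_j,\cdot,y_0)\to\varphi(t,\eta(\cdot),y_0)$ uniformly on $K$ for each fixed $t$. A diagonal argument now shows that $\mathcal E$ is closed under composition. For $\xi=\lim\varphi(t_k,\cdot,y_0)\in\mathcal E$, Lemma \ref{lCont} gives
\[
\xi(X)=\lim_{k\to\infty} J_{\sigma(t_k,y_0)}=X .
\]
Hence every idempotent of $\mathcal E$ is a retraction onto $X$. A compact semigroup contains an idempotent, so (1) follows.

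For $\xi\in G$, the closure of $\{\xi^m:m\ge2\}$ contains an idempotent, which must be the identity of $X$. So $\xi$ has an inverse in $G$. This proves (2). Statement (3) is immediate from the definition of $\mathcal E$.
\end{proof}

\begin{theorem}\label{thAP}
Suppose that the identity component of $G$ fixes a point $u\in X$. Then over every $y\in Y$ there is a Bohr almost periodic entire trajectory. Each of its Fourier exponents has a nonzero integer multiple in the frequency module of $Y$.
\end{theorem}

\begin{proof}
Put $M:=\omega(u,y_0)$. The fiber $M_{y_0}=Gu$ is a homogeneous space of a profinite group, so it is totally disconnected. A nonempty closed positively invariant subset of $M$ has a nonempty $G$-invariant fiber over $y_0$, and therefore contains $(u,y_0)$. Thus $M$ is minimal.

Step 1: distinct points of $X$ stay apart. Let $\varepsilon$ and $\delta$ be as in (C2) for $K$. Suppose that $v,v'\in X$ and $|\varphi(t,v,y_0)-\varphi(t,v',y_0)|<\delta$ for some $t\ge0$. Then the distance is less than $\varepsilon$ at all later times, and so $|v-v'|=|e(v)-e(v')|\le\varepsilon$.

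Step 2: the point $(u,y_0)$ is Lyapunov stable in $M$. Fix $\varepsilon>0$. By (C2) there is an open and closed subset $B\ni u$ of $M_{y_0}$ such that all the sets $B_t:=\varphi(t,B,y_0)$, $t\ge0$, have diameter less than $\varepsilon$. Put $B_t':=\varphi(t,M_{y_0}\setminus B,y_0)$. By Step 1 there is $\kappa\in(0,\varepsilon)$ such that $\operatorname{dist}(B_t,B'_t)>3\kappa$ for all $t\ge0$.

By Lemma \ref{lCont} and the equicontinuity of $Y$, there is $\delta>0$ with the following property: if $\rho(y,y_0)<\delta$, then $M_{\sigma(t,y)}$ lies in the $\kappa$-neighborhood of $M_{\sigma(t,y_0)}=B_t\cup B'_t$ for all $t\ge0$. Let
\[
U:=\{(v,y)\in M:\ |v-u|<\kappa,\ \rho(y,y_0)<\delta\}.
\]
For $(v,y)\in U$, the point $\varphi(t,v,y)$ is within $\kappa$ of exactly one of $B_t$ and $B'_t$. By continuity in $t$ it is always within $\kappa$ of $B_t$. Hence $|\varphi(t,v,y)-\varphi(t,u,y_0)|<2\varepsilon$ for all $t\ge0$.

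Step 3: since $M$ is minimal, the set of $\tau$ with $\pi(\tau,(u,y_0))\in U$ is relatively dense in $\R_+$. For such $\tau$, Step 2 gives $|\varphi(t+\tau,u,y_0)-\varphi(t,u,y_0)|<2\varepsilon$ for $t\ge0$. Therefore $|\varphi(\tau,v,y)-v|\le2\varepsilon$ for all $(v,y)\in M$. So every entire trajectory lying in $M$ is Bohr almost periodic, and there is one over each $y\in Y$.

It follows that $M$ and $Y$ are compact abelian groups with origins $(u,y_0)$ and $y_0$, and that $M\to Y$ is a homomorphism with totally disconnected kernel. Every character of $M$ has finite order on this kernel. This gives the statement on Fourier exponents.
\end{proof}

\section{Acyclic sets and their fixed point properties}\label{S4}

In Sections \ref{S4} and \ref{S5}, chains, homology and cohomology have coefficients in $\F:=\Z/2$, and the cohomology of compact sets is \v Cech cohomology. All actions are continuous, and $W^H$ is the set of points of $W$ fixed by $H$. We write $S_3=\langle r,s\rangle$, where $r$ has order $3$ and $s$ has order $2$.

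\subsection{The class $\mathcal A$}

Fixed point sets in an absolute retract need not be absolute retracts. We therefore use a larger class.

\begin{definition}\rm
A nonempty compact set $W\subset\R^7$ belongs to the class $\mathcal A$ if
\begin{enumerate}
\item[(a)] $\tilde H^*(W)=0$;
\item[(b)] whenever $K,K'\subseteq W$ are closed and $K'$ is a neighborhood of $K$ in $W$, the restriction $H^*(K')\to H^*(K)$ has finite rank.
\end{enumerate}
\end{definition}

Property (b) is a familiar form of cohomological local connectedness, and the next lemma collects standard facts.

\begin{lemma}\label{lA}
\begin{enumerate}
\item A retract of a set in $\mathcal A$ is in $\mathcal A$. In particular, every compact absolute retract in $\R^7$ is in $\mathcal A$.
\item Let $W\in\mathcal A$. Every closed neighborhood $K'$ of a point of $W$ contains a closed neighborhood $K$ of that point such that $\tilde H^*(K')\to\tilde H^*(K)$ is zero. In particular, $W$ is a Peano continuum.
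\item If a finite $2$-group $P$ acts on $W\in\mathcal A$, then $W^P\in\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Property (a) passes to retracts. If $p$ is the retraction, the map $H^*(K')\to H^*(K)$ factors through $H^*(p^{-1}K')\to H^*(p^{-1}K)$, so (b) passes as well. A cube satisfies (b), because a finite polyhedron can be placed between $K$ and $K'$.

(2) The first claim follows from (b) and the continuity of \v Cech cohomology. In degree zero it gives local connectedness, and (a) gives connectedness.

(3) By induction we may assume that $P$ has order $2$. By Smith's theorem $W^P$ is nonempty and satisfies (a); see \cite[ChIII, \S7]{Bre}.

Let $K'$ be a closed neighborhood of a closed set $K$ in $W^P$. Choose closed invariant sets $K=K_0\subseteq K_1\subseteq\dots\subseteq K_9$ in $W$, each a neighborhood of the preceding one, with $K_9^P\subseteq K'$. These sets have dimension at most $7$. So their Borel cohomology satisfies
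\[
H^8_P(K_i)\cong H^8_P(K_i^P)=\bigoplus_{q\ge0}H^q(K_i^P),
\]
naturally in $i$; see \cite[ChVII, \S1]{Bre}.

By (b), restriction from $K_{i+1}$ to $K_i$ has finite rank on each term $H^p(P;H^q(\cdot))$ of the Borel spectral sequence. Hence it has finite rank on each of the nine graded pieces of $H^8_P$. In other words, it raises the filtration modulo a finite-dimensional subspace. The composition of nine such maps has finite rank. Thus $H^*(K_9^P)\to H^*(K)$ has finite rank, and so does $H^*(K')\to H^*(K)$.
\end{proof}

Fix $W\in\mathcal A$, and let $U_\eta$ be its open $\eta$-neighborhood in $\R^7$. Let $L$ be a finite simplicial complex of dimension at most $7$, and let $q$ be a map from its vertices to $W$. For a simplex $\theta$ of $L$, we write $q(\theta)$ for the image of its vertex set.

A linear map $\lambda$ from $C_*(L)$ to the singular chains of $\R^7$ will be called {\em $(q,\varepsilon,\eta)$-small} if, for every $\theta$, the support of $\lambda(\theta)$ lies in $U_\eta$ and its union with $q(\theta)$ has diameter less than $\varepsilon$. Chain maps between simplicial or singular chain complexes are understood to preserve augmentation.

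\begin{lemma}\label{lSmall}
For every $\varepsilon>0$ there is $\delta>0$ such that for every $\eta>0$ there is $\eta'\in(0,\eta]$ with the following properties, for all $L$ and $q$:
\begin{enumerate}
\item if all the sets $q(\theta)$ have diameter less than $\delta$, then a $(q,\varepsilon,\eta)$-small chain map exists;
\item any two $(q,\delta,\eta')$-small chain maps are joined by a $(q,\varepsilon,\eta)$-small chain homotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove the following statement, with the same quantifiers:
\begin{enumerate}
\item[($*$)] for each $x\in W$, every reduced singular cycle in $U_{\eta'}\cap B(x,\delta)$ bounds in $U_\eta\cap B(x,\varepsilon)$.
\end{enumerate}
By Lemma \ref{lA}(2), we can cover $W$ by finitely many balls $B(x_i,\delta_i)$, with $x_i\in W$ and $\delta_i<\varepsilon/4$, so that restriction from $W\cap\bar B(x_i,\varepsilon/2)$ to $W\cap\bar B(x_i,2\delta_i)$ is zero on $\tilde H^*$. Put $\delta:=\min\delta_i$.

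Given $\eta$, choose a compact polyhedral neighborhood $Q_i$ of $W\cap\bar B(x_i,\varepsilon/2)$ inside $U_\eta\cap B(x_i,3\varepsilon/4)$. The finite-dimensional space $\tilde H^*(Q_i)$ restricts to zero on $W\cap\bar B(x_i,2\delta_i)$, hence on an open neighborhood of this set. That neighborhood contains $U_{\eta'}\cap B(x_i,2\delta_i)$ if $\eta'$ is small. Duality over $\F$ now gives ($*$).

Put $\varepsilon_7:=\varepsilon$. For $i=7,\dots,0$, let $2\varepsilon_{i-1}\le\varepsilon_i/3$ be a number $\delta$ given by ($*$) for $\varepsilon_i/3$. Given $\eta_7:=\eta$, let $\eta_{i-1}$ be the corresponding number $\eta'$ for $\eta_i$. Take $\delta:=\varepsilon_{-1}$ and $\eta':=\eta_{-1}$.

Both the chain map and the homotopy are built by induction on skeleta, so as to be $(q,\varepsilon_i,\eta_i)$-small on $i$-simplices. In (1) we start with $\lambda(v):=q(v)$. At an $i$-simplex $\theta$, the cycle to be filled lies in $U_{\eta_{i-1}}\cap B(x,2\varepsilon_{i-1})$ for any $x\in q(\theta)$, and ($*$) supplies the filling.
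\end{proof}

\subsection{Some facts from controlled algebra}

Let a finite group $\Gamma$ act simplicially on a finite simplicial complex $Z$, with the $l^1$-metric, and suppose that $Z^\Gamma=\emptyset$. Let $R$ be a ring. A {\em geometric module} is a free $R\Gamma$-module $R[B]$, where $B$ is a finite free $\Gamma$-set with an equivariant map $p:B\to Z$. A homomorphism between geometric modules is {\em $\varepsilon$-controlled} if its $(b',b)$ matrix entry vanishes whenever $p(b')$ and $p(b)$ are more than $\varepsilon$ apart.

We use the algebraic thin $h$-cobordism theorem in the form stated in \cite[\S2]{Bar}. It is a consequence of \cite[Theorem 5.3]{BL}.

\begin{theorem}[\cite{Bar,BL}]\label{thThin}
There is $\varepsilon_0>0$, depending only on $\dim Z$, with the following property. If an automorphism of a geometric module and its inverse are both $\varepsilon_0$-controlled, then its class lies in the image of the assembly map
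\[
H_1^\Gamma(E_{\mathcal F}\Gamma;\mathbf K_R)\to K_1(R\Gamma),
\]
where $\mathcal F$ is the family of proper subgroups of $\Gamma$.
\end{theorem}

\begin{coro}\label{corInd}
Let $e$ be an $\varepsilon_0$-controlled idempotent endomorphism of a geometric $\F\Gamma$-module. Then $[\operatorname{im}e]\in K_0(\F\Gamma)$ is a sum of classes induced from proper subgroups.
\end{coro}

\begin{proof}
Take $R:=\F[t,t^{-1}]$. The automorphism $te+1-e$ and its inverse $t^{-1}e+1-e$ are $\varepsilon_0$-controlled. The Bass--Heller--Swan decomposition is natural at the level of spectra \cite{LS}. So the assembly map $H_0^\Gamma(E_{\mathcal F}\Gamma;\mathbf K_{\F})\to K_0(\F\Gamma)$ is a direct summand of the map in Theorem \ref{thThin}, and $[te+1-e]$ has component $[\operatorname{im}e]$ in $K_0(\F\Gamma)$. Thus $[\operatorname{im}e]$ lies in the image of the assembly map in degree zero.

The negative $K$-groups of the artinian rings $\F H$ vanish \cite[ChXII]{Bass}. By the equivariant Atiyah--Hirzebruch spectral sequence, $H_0^\Gamma(E_{\mathcal F}\Gamma;\mathbf K_{\F})$ is therefore generated by the groups $K_0(\F H)$, $H\in\mathcal F$. On these groups the assembly map is induction.
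\end{proof}

We also need the following result of P. Balmer and M. Schlichting \cite[Theorem 2.8]{BS}, applied to the split exact structure.

\begin{theorem}[\cite{BS}]\label{thBS}
If all idempotents split in an additive category, then all idempotents split in the homotopy category of bounded complexes over it.
\end{theorem}

\subsection{A fixed point theorem}

For finite groups acting on finite complexes, statements like the next one follow by counting cells (cf. \cite{Oli75}). Here we replace the cells by a homotopy action on a controlled chain complex, a device used for transfers in \cite{BL}. We denote by $\Z_7$ the group of $7$-adic integers.

\begin{proposition}\label{prS3}
Every action of $\hat\Gamma:=S_3\times\Z_7$ on a set $W\in\mathcal A$ has a fixed point.
\end{proposition}

\begin{proof}
Suppose that there is none. Put $\Gamma:=\hat\Gamma/7\Z_7=S_3\times\Z/7$. A closed subgroup of $\hat\Gamma$ is the product of its intersections with the two factors, so no proper closed subgroup maps onto $\Gamma$. Hence $\Gamma$ has no fixed point in the compact space $W/7\Z_7$.

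Choose finitely many continuous functions on this space such that on each $\Gamma$-orbit one of them is nonconstant. Subtract their averages over $\Gamma$, take all their translates as coordinates, and normalize. We obtain an equivariant map $\psi:W\to Z$, where $Z$ is the unit sphere of a representation of $\Gamma$ without nonzero fixed vectors. We triangulate $Z$ equivariantly. The rest of the proof has three steps.

Step 1: a trace. Let $c:=(r,1)\in\Gamma$. It generates a subgroup of index $2$, and $scs^{-1}=c^8$. For a finite-dimensional $\F\Gamma$-module $M$ put $\tau(M):=\operatorname{tr}(c|M)\in\F$.

Suppose that $M$ is induced from a module $M'$ over a proper subgroup $H$. If $H\ne\langle c\rangle$, then $c$ fixes no coset of $H$, so $\tau(M)=0$. If $H=\langle c\rangle$, then
\[
\tau(M)=\operatorname{tr}(c|M')+\operatorname{tr}(c^8|M')=0,
\]
because a matrix over $\F$ has the same trace as its square. By Corollary \ref{corInd},
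\begin{equation}\label{eqTau}
\tau(\operatorname{im}e)=0\quad\text{for every $\varepsilon_0$-controlled idempotent }e .
\end{equation}

On the other hand, let $V:=\F^2$, with $\Gamma$ acting through $S_3=GL_2(\F)$. This module is simple. It is projective, since it is free over the Sylow subgroup $\langle s\rangle$. So $V\cong\F\Gamma\, v$ for an idempotent $v=\sum_{\beta\in\Gamma}v_\beta\beta$. The characteristic polynomial of $r$ on $V$ is $x^2+x+1$, so $\tau(V)=1$.

Step 2: a homotopy action. We claim that for every $\mu>0$ there are a finite connected complex $L$ of dimension at most $7$, a point $p(\theta)\in Z$ for each simplex $\theta$, and chain maps $b_\beta:C_*(L)\to C_*(L)$, $\beta\in\Gamma$, with the properties below. We say that a linear map {\em follows $\beta$} if it sends each $\theta$ to a sum of simplices $\theta'$ with $p(\theta')$ within $\mu$ of $\beta p(\theta)$.
\begin{enumerate}
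\item[(i)] The boundary operator follows $1$, and $b_\beta$ follows $\beta$.
\item[(ii)] $b_\beta b_{\beta'}$ is joined to $b_{\beta\beta'}$ by a chain homotopy which follows $\beta\beta'$.
\item[(iii)] $b_\beta$ induces the identity on $H_0(L)=\F$ and zero on $H_i(L)$ for $i>0$.
\end{enumerate}

The order of the choices matters. Take $\varepsilon>0$ small compared with $\mu$, take $\delta<\varepsilon$ from Lemma \ref{lSmall}, and then take $\varepsilon'>0$ small compared with $\delta$. Let $L$ be a triangulation of the union of the closed cubes of a fine grid in $\R^7$ which meet $W$. Let $q$ send each vertex to a nearest point of $W$, and choose $p(\theta)\in\psi(q(\theta))$. The compact group $\hat\Gamma$ acts equicontinuously. So we can take the cubes of diameter less than $\varepsilon'$, and so small that Lemma \ref{lSmall}(1) applies, with $\varepsilon'$ in place of $\varepsilon$, to all the maps $\gamma q$, $\gamma\in\hat\Gamma$.

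Since $W$ is acyclic, there is $\eta>0$ such that $U_\eta\subseteq L$ and this inclusion is zero on reduced homology. Take $\eta'$ from Lemma \ref{lSmall} for $\varepsilon$ and $\eta$. For each $\gamma\in\hat\Gamma$ choose a $(\gamma q,\varepsilon',\eta')$-small chain map $\lambda_\gamma$.

Let $\Pi$ be a chain map from the singular to the simplicial chains of $L$ which sends each singular simplex into the smallest subcomplex containing its image. It exists because singular and simplicial homology agree on all subcomplexes. Put $a_\gamma:=\Pi\lambda_\gamma$. These maps satisfy (iii) by the choice of $\eta$.

If $\theta'$ occurs in $a_{\gamma'}(\theta)$, then every point of $q(\theta')$ is within $3\varepsilon'$ of every point of $\gamma'q(\theta)$. By equicontinuity, if $\varepsilon'$ was chosen small enough, then $\lambda_\gamma a_{\gamma'}$ is $(\gamma\gamma'q,\delta/2,\eta')$-small for all $\gamma,\gamma'$. Choose $m\ge1$ so that $7^m\Z_7$ moves the points of $W$ by less than $\delta/4$. If $\gamma''\equiv\gamma\gamma'$ modulo $7^m\Z_7$, then $\lambda_\gamma a_{\gamma'}$ and $\lambda_{\gamma''}$ are both $(\gamma''q,\delta,\eta')$-small. By Lemma \ref{lSmall}(2) they are joined by a $(\gamma''q,\varepsilon,\eta)$-small homotopy. Applying $\Pi$, we get $a_\gamma a_{\gamma'}\simeq a_{\gamma''}$.

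The map $\psi$ is equivariant and uniformly continuous. So, for small $\varepsilon$, the boundary operator follows $1$, the map $a_\gamma$ follows the image of $\gamma$ in $\Gamma$, and the homotopy follows the image of $\gamma''$.

Finally, fix a set of representatives of $\hat\Gamma/7^m\Z_7$. Let $b_\beta$ be the sum of the maps $a_\gamma$ over the representatives $\gamma$ lying above $\beta$. The number $7^{m-1}$ of summands is odd. Hence (iii) holds and $b_\beta b_{\beta'}\simeq7^{m-1}b_{\beta\beta'}=b_{\beta\beta'}$. The claim is proved.

Step 3: the contradiction. Consider the complex $D:=\F\Gamma\otimes C_*(L)$ of geometric modules, with the basis element $\alpha\otimes\theta$ placed at $\alpha p(\theta)$. Define an $\F\Gamma$-linear chain endomorphism of $D$ by
\[
T(\alpha\otimes\theta):=\sum_{\beta\in\Gamma}v_\beta\,\alpha\beta\otimes b_{\beta^{-1}}(\theta).
\]
By (i), $T$ and the differential are $\mu$-controlled. By (ii) and $v^2=v$, there is a $\mu$-controlled $\F\Gamma$-linear homotopy $T^2\simeq T$. By (iii), the image of $T$ on homology is $\F\Gamma\,v\cong V$, in degree zero. Let $(D_j,T_j)$ be these data for $\mu=1/j$.

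Let $\mathcal C$ be the additive category whose objects are sequences of geometric $\F\Gamma$-modules, and whose morphisms are sequences of homomorphisms with control tending to zero. Then $(D_j)$ is a bounded complex over $\mathcal C$, and $(T_j)$ is an idempotent in the homotopy category. By Theorem \ref{thBS}, this idempotent has an image $(Q_j)$ which is a bounded complex over the idempotent completion of $\mathcal C$.

Evaluating at the index $j$, we see that $H_*(Q_j)$ is the image of $H_*(T_j)$, that is, $V$. For large $j$, each of the finitely many terms $Q_{j,i}$ of $Q_j$ is the image of an $\varepsilon_0$-controlled idempotent. The Hopf trace formula and \eqref{eqTau} give
\[
1=\tau(V)=\sum_i\tau(Q_{j,i})=0,
\]
a contradiction.
\end{proof}

\begin{theorem}\label{thS3}
Let $A$ be a compact connected metrizable abelian group. Then every action of $S_3\times A$ on a set $W\in\mathcal A$ has a fixed point.
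\end{theorem}

\begin{proof}
The character group $\hat A$ is countable and torsion free. Any finitely many nonzero characters generate a free abelian group. So they all have nonzero image under some homomorphism from that group to the Pr\"ufer group $\Z[1/7]/\Z$. By divisibility this homomorphism extends to $\hat A$.

By duality we get homomorphisms $\Z_7\to A$, with images $A_j$, such that each nontrivial character of $A$ is nontrivial on $A_j$ for all large $j$. The Haar measures of the $A_j$ then converge to that of $A$. So every nonempty open subset of $A$ meets $A_j$ for all large $j$. By Proposition \ref{prS3} there is a point $x_j\in W$ fixed by $S_3\times A_j$. Any limit point of $\{x_j\}$ is fixed by $S_3\times A$.
\end{proof}

\section{Compact connected groups: existence of fixed points and of almost periodic motions}\label{S5}

We will use three classical facts.
\begin{enumerate}
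\item[(F1)] A closed smooth $d$-manifold which embeds topologically in $\R^7$ has $d\le6$, and its dual Stiefel--Whitney classes $\bar w_i$ vanish for $i\ge7-d$ \cite{Thom,Wu}. In particular $\R P^4$ does not embed, since $\bar w_3\ne0$. An embedded $6$-manifold has total Stiefel--Whitney class $1$, and hence even Euler characteristic.
\item[(F2)] If a compact Lie group $G$ acts on a compact metric space $X$, then each orbit $Gx$ is an equivariant retract of an invariant neighborhood \cite[ChII, \S5]{Bre}. The preimage $\Sigma$ of $x$ is called a {\em slice}. If $g\Sigma$ meets $\Sigma$, then $g$ belongs to the stabilizer $G_x$.
\item[(F3)] A {\em triod} is a union of three arcs which have a common endpoint and are otherwise disjoint. A Peano continuum containing no triod is a point, an arc or a circle \cite[ChVIII]{Nad}.
\end{enumerate}

\begin{remark}\label{remSlice}\rm
In (F2), let $P\subseteq G_x$ be a finite subgroup with no nonzero fixed vector in the tangent space of $G/G_x$ at the base point. Then $x$ is isolated in $(Gx)^P$. The retraction maps $P$-fixed points to $P$-fixed points, so a neighborhood of $x$ in $X^P$ lies in $\Sigma$.
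\end{remark}

\subsection{The group $SU(2)$}

In this subsection $G=SU(2)$, with Lie algebra $\mathfrak g$. Let $\Gamma\subset G$ be the binary octahedral group, that is, the preimage of the rotation group of a cube. It is a maximal proper closed subgroup of $G$. Let $P\subset\Gamma$ be the normal quaternion subgroup of order $8$, so that $\Gamma/P=S_3$. Let $D\subset\Gamma$ be the preimage of $\langle s\rangle$. It has order $16$, and its image in $SO(3)$ is the dihedral group preserving one coordinate axis of the cube.

\begin{lemma}\label{lTriod}
Let $G$ act on a compact set $X\subset\R^7$, let $G_x=\Gamma$, and let $\Sigma$ be a slice at $x$. Then $\Sigma^P$ contains no triod such that $s$ fixes one leg pointwise and interchanges the other two.
\end{lemma}

\begin{proof}
Suppose that it does. Parametrize the legs from the center by $\ell_0,\ell_{\pm1}:[0,1]\to\Sigma^P$ so that $s\ell_k=\ell_{-k}$. Define a continuous map $m$ on the closed unit disk of $\mathbb C$ by
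\[
m\bigl(\varrho e^{i(\vartheta+2\pi k/3)}\bigr):=\ell_k\bigl(\varrho\cos(3\vartheta/2)\bigr),\qquad |\vartheta|\le\pi/3,\quad k=0,\pm1 .
\]
Let $D$ act on $\mathbb C$ through $D/P$ by complex conjugation. Then $m$ is $D$-equivariant. Moreover, $m(z)\ne m(-z)$ for $z\neq 0$. Indeed, $z$ and $-z$ never lie in the same one of the three sectors, and they never both lie on boundary rays.

For $g\in G$ and $(\xi,z)$ in a small sphere about the origin of $\mathfrak g\oplus\mathbb C$, put
\[
\Phi(g,\xi,z):=g\exp(\xi)\,m(z)-g\exp(-\xi)\,m(-z)\in\R^7 .
\]
If $\Phi(g,\xi,z)=0$, then $\exp(2\xi)\in\Gamma$ by (F2). This forces $\xi=0$ and then $z=0$. So $\Phi$ does not vanish. It is odd in $(\xi,z)$, and it is invariant under $(g,\xi,z)\mapsto(gd^{-1},\operatorname{Ad}(d)\xi,dz)$ for $d\in D$.

Hence $\Phi/|\Phi|$ is a fiberwise odd map to $S^6$ from the sphere bundle of
\[
\mathcal V:=G\times_D(\mathfrak g\oplus\mathbb C)\longrightarrow G/D .
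\]
It induces a map from the projective bundle $\mathbb P(\mathcal V)$ to $\R P^6$ which pulls the generator of $H^1$ back to the tautological class $w$. Therefore
\begin{equation}\label{eqw}
w^7=0 .
\end{equation}

The bundle $G\times_D\mathfrak g$ is trivial. So $\mathcal V$ is the sum of a trivial bundle of rank $4$ and the line bundle associated with the double covering $G/P\to G/D$. Let $a\in H^1(G/D)$ be the class of this covering. Then $H^*(\mathbb P(\mathcal V))$ is free over $H^*(G/D)$ on $1,w,\dots,w^4$, with the relation $w^5=aw^4$. Thus $w^7=a^3w^4$, and \eqref{eqw} gives $a^3=0$.

But $a$ is the pullback of the class $a_0\in H^1(G/\Gamma)$ defined by the sign character of $S_3$. The closed $3$-manifold $G/\Gamma$ has $H_1(G/\Gamma;\Z)=\Gamma/[\Gamma,\Gamma]=\Z/2$. So $a_0$ spans $H^1(G/\Gamma)$ and does not lift to a class with coefficients in $\Z/4$. Hence $a_0^2=Sq^1a_0\ne0$, and $a_0^3\ne0$ by Poincar\'e duality. The covering $G/D\to G/\Gamma$ has odd degree $3$, so $a^3\ne0$. This is a contradiction.
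\end{proof}

The lemma allows us to remove the points with octahedral stabilizer without leaving the class $\mathcal A$.

\begin{lemma}\label{lSU2}
Let $G=SU(2)$ act on $X\in\mathcal A$. Then $X^P\setminus(X^\Gamma\setminus X^G)$ belongs to $\mathcal A$.
\end{lemma}

\begin{proof}
Put $W:=X^P$ and $\Omega:=X^\Gamma\setminus X^G$. By Lemma \ref{lA}, both $W$ and $X^D$ are Peano continua in $\mathcal A$. Every point of $\Omega$ has stabilizer exactly $\Gamma$.

Let $g\in G$ cover the rotation by $\pi/4$ about the axis of $D$. It normalizes $D$ but not $\Gamma$. The points of $g\Omega$ have stabilizer $g\Gamma g^{-1}$, so
\begin{equation}\label{eqg}
g\Omega\subseteq X^D\setminus X^\Gamma .
\end{equation}

We show that $\Omega$ is open in $W$. Let $x\in\Omega$. By Remark \ref{remSlice}, $x$ has a connected open $s$-invariant neighborhood $U$ in $W$ which lies in a slice at $x$. Suppose that $U\not\subseteq X^D$.

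The space $U/\langle s\rangle$ is a connected open subset of a Peano continuum, so it is arcwise connected. Take an arc in it from a point outside $X^D$ to $x$, and stop at its first point $x'$ in $X^D$. This arc lifts to two arcs in $U$ which are interchanged by $s$ and meet each other and $X^D$ only at $x'$. By \eqref{eqg} the Peano continuum $X^D$ has more than one point, so $X^D\cap U$ contains an arc starting at $x'$. These three arcs contradict Lemma \ref{lTriod}.

Thus $X^D$ is a neighborhood of $x$ in $W$. So is $rX^D$, and hence so is $X^D\cap rX^D=X^\Gamma$. Since $X^G$ is closed, $\Omega$ is open in $W$.

Now $W$ is the union of the closed sets $X^\Gamma$ and $W\setminus\Omega$, whose intersection is $X^G$. The map equal to $g$ on the first set and to the identity on the second is therefore continuous. By \eqref{eqg} it retracts $W$ onto $W\setminus\Omega$. It remains to apply Lemma \ref{lA}(1).
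\end{proof}

\subsection{The other simple groups}

For $G=SU(3)$, let $\Gamma$ be the group of monomial matrices in $G$ whose nonzero entries are fourth roots of unity. Let $P$ be its diagonal subgroup. Again $P$ is a $2$-group and $\Gamma/P=S_3$.

Write $\mathfrak g=\mathfrak t\oplus\mathfrak m$, where $\mathfrak t$ is the diagonal part and $\mathfrak m$ is the sum of the three root planes. The six roots restrict to distinct nontrivial characters of $P$, and $\Gamma$ permutes them transitively. So $\mathfrak t$ and $\mathfrak m$ are irreducible $\Gamma$-modules of dimensions $2$ and $6$. Note that $\mathfrak m$ generates $\mathfrak g$.

\begin{lemma}\label{lSimple}
Let a compact simply connected simple Lie group $G$ act on a compact set $X\subset\R^7$.
\begin{enumerate}
\item If $G=SU(3)$, then $X^\Gamma=X^G$.
\item If $G$ is neither $SU(2)$ nor $SU(3)$, then $X^P=X^G$ for some finite $2$-subgroup $P$.
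\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $H\supseteq\Gamma$ be a proper stabilizer. Its Lie algebra is $\Gamma$-invariant and has codimension at most $6$, so it equals $\mathfrak t$. Then $H$ is the normalizer of the maximal torus, and $G/H$ is a $6$-manifold with Euler characteristic $1$. This contradicts (F1).

(2) Let $T$ be a maximal torus, with Lie algebra $\mathfrak t$. Choose $k\ge1$ so that the roots restrict to distinct nontrivial characters of $T_k:=\{t\in T:t^{2^k}=1\}$. The normalizer of $T$ contains a finite group which is an extension of the Weyl group by a $2$-group \cite{Tits}. Let $P$ be generated by $T_k$ and a Sylow $2$-subgroup of that finite group. Then $P$ is a finite $2$-group.

Let $H\supseteq P$ be a proper stabilizer. Its Lie algebra $\mathfrak h$ is $T_k$-invariant, so it is the sum of a subspace of $\mathfrak t$ and some root planes. Not all root planes occur, because they generate $\mathfrak g$. So $\mathfrak h+\mathfrak t$ is the Lie algebra of a closed subgroup of maximal rank and of codimension $d\in\{2,4,6\}$. Since $G$ acts almost effectively on the quotient, $10\le\dim G\le d(d+1)/2$. Hence either $d=6$, or $d=4$, $G=Spin(5)$ and $\mathfrak h+\mathfrak t=\mathfrak{so}(4)$.

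In both cases $\mathfrak t\subseteq\mathfrak h$. For $d=6$ this follows from $\dim G/H\le6$. For $d=4$ it holds because $\mathfrak{so}(4)$ is generated by its root planes. So $\chi(G/H)$ is the index of $N_H(T)/T$ in the Weyl group, and this index is odd by the choice of $P$. Thus $G/H$ is either a $6$-manifold with odd Euler characteristic or $\R P^4$. Both contradict (F1).
\end{proof}

\subsection{The main theorems}

\begin{theorem}[Fixed points]\label{thFix}
Every continuous action of a compact connected group on a set $X\in\mathcal A$ has a fixed point. In particular, this holds for every compact absolute retract which embeds in $\R^7$.
\end{theorem}

\begin{proof}
Step 1: reductions. Dividing by the kernel of the action, we may assume that the group is metrizable. It is then a quotient of $A\times\prod_iG_i$, where $A$ is compact, connected, metrizable and abelian, and the $G_i$ are simply connected simple compact Lie groups \cite[Theorem 9.24]{HM}. By compactness of $X$ it suffices to treat finitely many factors $G_i$.

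If some $G_i$ is neither $SU(2)$ nor $SU(3)$, we discard it and replace $X$ by $X^{G_i}$. This set is in $\mathcal A$ by Lemmas \ref{lSimple}(2) and \ref{lA}(3). So the group is $A\times S$, where $S=G_1\times\dots\times G_l$ and each $G_i$ is $SU(2)$ or $SU(3)$. If $l=0$, Theorem \ref{thS3} applies directly. Let $l\ge1$, and let $P_i\subset\Gamma_i\subset G_i$ be the subgroups defined above.

Put $X_0:=X$ and
\[
X_i:=X_{i-1}^{P_i}\setminus\bigl(X_{i-1}^{\Gamma_i}\setminus X_{i-1}^{G_i}\bigr),\qquad i=1,\dots,l .
\]
The set $X_i$ is invariant under $A$, $\Gamma_1,\dots,\Gamma_i$ and $G_{i+1},\dots,G_l$. By induction it belongs to $\mathcal A$: use Lemma \ref{lSU2} for $SU(2)$, and Lemmas \ref{lSimple}(1) and \ref{lA}(3) for $SU(3)$. So $A\times S_3^{\,l}$ acts on $W:=X_l\in\mathcal A$, and
\begin{equation}\label{eqStar}
\text{a point of $W$ fixed by $\Gamma_i$ is fixed by $G_i$.}
\end{equation}

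Let $\Delta\cong S_3$ be the diagonal of $S_3^{\,l}$, and let $s_i$ be the copy of $s$ in the $i$-th factor. The group $S_3^{\,l}$ is generated by $\Delta$ and $s_1,\dots,s_l$. Put $\Omega:=W^\Delta\setminus X^S$. By \eqref{eqStar},
\begin{equation}\label{eqNo}
\text{no point of $\Omega$ is fixed by all of $s_1,\dots,s_l$.}
\end{equation}
By Theorem \ref{thS3} there is a point $x_0\in W$ fixed by $\Delta\times A$. If $x_0\in X^S$ we are done, so assume that $x_0\in\Omega$.

Step 2: each $x\in\Omega$ has a neighborhood in $W$ which contains no triod. Let $\mathfrak m_i:=\mathfrak g_i$ if $G_i=SU(2)$, and let $\mathfrak m_i$ be the sum of the root planes if $G_i=SU(3)$. The Lie algebra $\mathfrak h$ of $S_x$ is invariant under the preimage of $\Delta$ in $\prod\Gamma_i$. Under this group each $\mathfrak m_i$ is irreducible. It occurs only once in the Lie algebra of $S$, because $P_i$ acts nontrivially on $\mathfrak m_i$ and trivially on its orthogonal complement. Hence for each $i$ either $\mathfrak m_i\subseteq\mathfrak h$, in which case $G_i$ fixes $x$, or $\mathfrak m_i\perp\mathfrak h$.

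If only one factor $G_i$ moved $x$, then $x$ would be fixed by $\Gamma_i$, contrary to \eqref{eqStar}. So at least two factors move $x$. Since $\dim Sx\le6$, there are exactly two, both are $SU(2)$, and the tangent space of the orbit is $\mathfrak m_i\oplus\mathfrak m_j$. This space has no nonzero vector fixed by $P_1\times\dots\times P_l$. By Remark \ref{remSlice}, a neighborhood $U$ of $x$ in $W$ lies in a slice.

Let $B$ be a small open ball about the origin in $\mathfrak m_i\oplus\mathfrak m_j\cong\R^6$. By (F2), the map $(\xi,z)\mapsto\exp(\xi)z$ from $B\times U$ to $\R^7$ is injective. If $U$ contained a triod, two of its legs would contain an open arc $I$ through the center. By invariance of domain the image of $B\times I$ is open, so it would contain other points of the third leg. This contradicts injectivity.

Step 3: the set $\Omega$ is open in $W$ and is a $1$-manifold, possibly with boundary. Let $x\in\Omega$ and $\bar s:=s_1\cdots s_l\in\Delta$. The set $W^{\bar s}$ is connected by Lemma \ref{lA}, and it is invariant under each $s_i$. By \eqref{eqNo} it is not $\{x\}$. So $x$ is not isolated in $W^{\bar s}$.

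Take a connected open $\Delta$-invariant neighborhood $U$ of $x$ in $W$ which contains no triod. Every point of a Peano continuum has arbitrarily small neighborhoods which are Peano continua. So, by (F3), $U$ is a $1$-manifold, possibly with boundary. It is not a circle, for then it would be all of the acyclic continuum $W$. So $U$ is an interval. A nontrivial homeomorphism of finite order of an interval has order $2$ and exactly one fixed point. Hence $\Delta$ acts trivially on $U$. Since $X^S$ is closed, Step 3 follows.

Step 4: let $I$ be the component of $x_0$ in $\Omega$. It is open in $W$ and $A$-invariant. The $2$-group $\langle s_1,\dots,s_l\rangle$ has a fixed point in $W$, so $\Omega\ne W$ by \eqref{eqNo}. As $W$ is connected, $I$ is not closed in $W$. In particular $I$ is an interval.

The connected group $A$ preserves the order of $I$. So it fixes the largest point of each of its orbits, and thus acts trivially on $I$. Take $x_*\in\overline I\setminus I$. This point is fixed by $A$ and by $\Delta$. It is not in $\Omega$, because $I$ is closed in $\Omega$. Hence $x_*\in X^S$, and $x_*$ is fixed by $A\times S$. The proof is complete.
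\end{proof}

By Theorem \ref{thGroup}, we can apply Theorem \ref{thFix} to the identity component of the group acting on $J_{y_0}$. Together with Theorem \ref{thAP} this gives the following result.

\begin{theorem}[Almost periodic motions]\label{thMain}
Assume that (C1)--(C2) hold and that $J_{y_0}$ is homeomorphic to a subset of $\R^7$. Then over every $y\in Y$ the cocycle $\varphi$ has a Bohr almost periodic entire trajectory. Each of its Fourier exponents has a nonzero integer multiple in the frequency module of $Y$.
\end{theorem}

\section{Applications}\label{S6}

\subsection{Ordinary differential equations: the case $n\le7$}

Let $f\in C(\R\times\R^n,\R^n)$. The hypotheses of Bronshtein's conjecture for equation \eqref{eq1} are the following.

\textbf{Condition (A1).} The function $f$ is positively regular, and it is Bohr almost periodic in $t$ uniformly w.r.t. $x$ on compact sets.

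\textbf{Condition (A2).} There is $R>0$ such that $\limsup_{t\to+\infty}|\varphi(t,u,f)|\le R$ for all $u\in\R^n$.

\textbf{Condition (A3).} The maps $\varphi(t,\cdot,g)$, $t\ge0$, $g\in H(f)$, are equicontinuous on every compact subset of $\R^n$.

\begin{theorem}\label{thODE}
Let $n\le7$ and assume (A1)--(A3). Then every equation $x'=g(t,x)$ with $g\in H(f)$, and in particular \eqref{eq1}, has a Bohr almost periodic solution whose Fourier exponents lie in the rational span of those of $f$.
\end{theorem}

\begin{proof}
By (A1), the solutions form a cocycle on $E=\R^n$ over the shift system on $Y=H(f)$, which is compact, minimal and almost periodic. Conditions (A2) and (A3) are (C1) and (C2) with $y_0=f$. Since $J_{y_0}\subset\R^n\subseteq\R^7$, Theorem \ref{thMain} applies.
\end{proof}

\subsection{Ordinary differential equations: the case $n\ge8$}

We rely on the following result.

\begin{theorem}[R. Oliver \cite{Oli79}]\label{thOliver}
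The group $SO(3)$ has a smooth action without fixed points on the closed unit ball $B^8\subset\R^8$.
\end{theorem}

We will drive this action by a linear skew-symmetric system. Almost periodic systems of this type without nontrivial almost periodic solutions are well known (see, e.g., \cite{Ves}). We need a more precise property, which we obtain from an infinite product in the spirit of Anosov and Katok.

\begin{lemma}\label{lCoc}
Let $\Lambda$ be a dense subgroup of $\R$. There is a $C^\infty$ Bohr almost periodic function $a:\R\to\mathfrak{so}(3)$, with Fourier exponents in $\Lambda$, such that the solution of $\Psi'=a(t)\Psi$, $\Psi(0)=I$, has the following property. For every $p\in SO(3)$ there is a sequence $\{\tau_k\}$ with $\Psi(t+\tau_k)\to\Psi(t)p$ locally uniformly in $t$.
\end{lemma}

\begin{proof}
Choose $\xi_k\in\mathfrak{so}(3)$ with $\|\xi_k\|\le\pi$ such that the points $p_k:=\exp\xi_k$ are dense in $SO(3)$. We define $\lambda_k\in\Lambda$ and $t_k>0$ inductively, and put
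\[
h_k(t):=\exp\Bigl(\frac{1-\cos\lambda_kt}{2}\,\xi_k\Bigr),\qquad\Psi_k:=h_1\cdots h_k,\qquad \Psi_0:=I .
\]
The function $\Psi_{k-1}$ is almost periodic. So there is $l_k$ such that every interval of length $l_k$ contains a $1/k$-almost period of $\Psi_{k-1}$. Choose
\[
0<\lambda_k\le2^{-k}(1+l_k+t_1+\dots+t_{k-1})^{-1},
\]
and let $t_k\in[\pi/\lambda_k,\pi/\lambda_k+l_k]$ be such an almost period.

The functions $\Psi_k$ converge locally uniformly to a function $\Psi$. The functions $\Psi_k'\Psi_k^{-1}$ are the partial sums of the uniformly convergent series
\begin{equation}\label{eqa}
a(t):=\sum_{j\ge1}\frac{\lambda_j}{2}\sin(\lambda_jt)\,\Psi_{j-1}(t)\xi_j\Psi_{j-1}(t)^{-1}.
\end{equation}
So $a$ is almost periodic with exponents in $\Lambda$, and $\Psi'=a\Psi$. By induction on the order, the derivatives of $\Psi_k$ of each order are bounded uniformly in $k$ and $t$. Hence \eqref{eqa} converges with all derivatives.

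Finally,
\[
\Psi(t+t_k)=\Psi_{k-1}(t+t_k)\,h_k(t+t_k)\prod_{j>k}h_j(t+t_k).
\]
Let $t$ stay bounded and $k\to\infty$. The first factor tends to $\Psi(t)$. The difference between the second factor and $p_k$ tends to zero, since $\lambda_k(t+t_k)\to\pi$. The third factor tends to $I$, since $\sum_{j>k}\lambda_j(|t|+t_k)\to0$. It remains to take a subsequence along which $p_k\to p$.
\end{proof}

\begin{theorem}\label{thEx}
Let $n\ge8$ and let $\Lambda$ be a dense subgroup of $\R$. There is a function $f\in C^\infty(\R\times\R^n,\R^n)$, with Fourier exponents in $\Lambda$, which satisfies (A1)--(A3) and has the following properties:
\begin{enumerate}
\item $\limsup_{t\to+\infty}|\varphi(t,u,g)|\le1$, uniformly in $g\in H(f)$ and in $u$ from bounded sets;
\item there is $C>0$ such that $|\varphi(t,u,g)-\varphi(t,v,g)|\le C|u-v|$ for all $t\ge0$, $u,v\in\R^n$ and $g\in H(f)$;
\item no equation $x'=g(t,x)$, $g\in H(f)$, has a Levitan almost periodic solution. In particular, none has an almost automorphic or a Bohr almost periodic solution.
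\end{enumerate}
For $\Lambda=\Z+\omega\Z$, with any irrational $\omega$, the function $f$ is quasi-periodic with frequencies $1$ and $\omega$.
\end{theorem}

\begin{proof}
It suffices to treat $n=8$; for larger $n$ we add the equation $v'=-v$ in $\R^{n-8}$.

Step 1: the equation. Take the action from Theorem \ref{thOliver}. By the equivariant collar theorem and the uniqueness of collars, we may conjugate it by a diffeomorphism of $B^8$ so that $p\cdot(\varrho z)=\varrho\,(p\cdot z)$ for $|z|=1$ and $\varrho$ close to $1$. The same formula for $\varrho\ge1$ extends it to a smooth action on $\R^8$. The maps $x\mapsto p\cdot x$ have a common Lipschitz constant $C$, and they preserve $|x|$ outside $B^8$.

For $\xi\in\mathfrak{so}(3)$ put $V_\xi(x):=\frac{d}{dt}\exp(t\xi)\cdot x\big|_{t=0}$. Let $\chi:\R_+\to[0,1]$ be a smooth nondecreasing function which vanishes exactly on $[0,1]$. With $a$ from Lemma \ref{lCoc}, define
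\[
f(t,x):=V_{a(t)}(x)-\chi(|x|)\,x .
\]

Let $\psi_t$ be the flow of the field $-\chi(|x|)x$. It is the identity on $B^8$, and outside $B^8$ it decreases the radius strictly to $1$ without changing the direction. So it commutes with the action. It is nonexpansive for $t\ge0$, because $\chi(|x|)x$ is the gradient of a convex function.

Every $g\in H(f)$ is obtained from $f$ by replacing $a$ with some $b\in H(a)$. Its solutions are
\[
\varphi(t,u,g)=\Psi_b(t)\cdot\psi_t(u),\qquad\text{where }\Psi_b'=b\Psi_b,\quad\Psi_b(0)=I .
\]
This gives (1), (2) and (A1)--(A3).

Step 2: there is no Bohr almost periodic solution. If one equation in the hull had such a solution, then a limit of its translates would be one for $f$. So we consider $f$ only. The norm of a solution decreases strictly outside $B^8$. Hence an almost periodic solution has the form $u_x(t):=\Psi(t)\cdot x$ with $x\in B^8$.

By Lemma \ref{lCoc}, for each $p\in SO(3)$ there is a sequence of time translations which in the limit sends $u_z$ to $u_{p\cdot z}$, for every $z\in B^8$. In particular, all the functions $u_z$ with $z\in SO(3)\cdot x$ lie in the hull of $u_x$. On this hull locally uniform convergence is uniform, and the translations are commuting isometries. So their limits commute, and
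\[
pq\cdot x=qp\cdot x\qquad\text{for all }p,q\in SO(3).
\]
Thus $x$ is fixed by all commutators, and hence by $SO(3)$. This contradicts the choice of the action.

Step 3: let $u$ be a Levitan almost periodic solution of the equation with coefficient $b\in H(a)$. By definition there is a Bohr almost periodic point $y$ of some dynamical system such that $u(\cdot+t_k)\to u$ locally uniformly whenever $\sigma(t_k,y)\to y$. As in Step 2, $u$ lies in $B^8$.

Let $Y'$ be the hull of the pair $(b,y)$; passing to a completion if necessary, it is compact, minimal and almost periodic. Let $M\subseteq B^8\times Y'$ be the orbit closure of $(u(0),b,y)$. Its fiber over $(b,y)$ is a single point. The flow preserves distances within fibers, measured in an $SO(3)$-invariant metric on $B^8$. Every orbit in $Y'$ accumulates at $(b,y)$, so all fibers of $M$ are single points. Thus $M$ is the graph of a continuous function on $Y'$, and $u$ is Bohr almost periodic. This contradicts Step 2.
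\end{proof}

Theorems \ref{thODE} and \ref{thEx} together give the result announced in the introduction.

\begin{coro}
Bronshtein's conjecture holds in $\R^n$ if and only if $n\le7$.
\end{coro}

\subsection{Functional-differential equations and parabolic systems}

Theorem \ref{thMain} places no restriction on the dimension of $E$. So it also applies to the cocycles generated by almost periodic functional-differential equations, with $E=C([-r,0],\R^n)$, and by parabolic systems, with $E=C(\overline D,\R^n_+)$. These cocycles are described in \cite[\S6]{CL}. Here no monotonicity is needed.

\begin{coro}
Suppose that such a cocycle satisfies (C2) and has a compact global attractor. If some fiber of the attractor embeds in $\R^7$, then every equation in the hull has a Bohr almost periodic solution. This is the case, in particular, if some fiber has covering dimension at most $3$.
\end{coro}

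\begin{proof}
Let $y_0$ be the base point of that fiber. Condition (C1) holds, and $J_{y_0}$ is contained in the fiber. So Theorem \ref{thMain} applies. A compact metric space of dimension at most $3$ embeds in $\R^7$ by the Menger--N\"obeling theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} P. Balmer and M. Schlichting, Idempotent completion of triangulated categories, {\em J. Algebra} {\bf 236} (2001), 819--834.

\bibitem{Bar} A. Bartels, On proofs of the Farrell--Jones conjecture, in: {\em Topology and Geometric Group Theory}, Springer, 2016; arXiv:1210.1044.

\bibitem{BL} A. Bartels and W. L\"uck, The Borel conjecture for hyperbolic and CAT(0)-groups, {\em Ann. of Math.} {\bf 175} (2012), 631--689.

\bibitem{Bass} H. Bass, {\em Algebraic $K$-Theory}, Benjamin, New York, 1968.

\bibitem{Bre} G. E. Bredon, {\em Introduction to Compact Transformation Groups}, Academic Press, New York, 1972.

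\bibitem{Bro} I. U. Bronshtein, {\em Extensions of Minimal Transformation Groups}, Shtiintsa, Kishinev, 1975 (in Russian); English translation: Sijthoff \& Noordhoff, 1979.

\bibitem{Che} D. Cheban, I. U. Bronshtein's conjecture for monotone nonautonomous dynamical systems, arXiv:1711.11292.

\bibitem{CL} D. Cheban and Z. Liu, Poisson stable motions of monotone nonautonomous dynamical systems, arXiv:1711.09316.

\bibitem{CM} P. E. Conner and D. Montgomery, An example for $SO(3)$, {\em Proc. Nat. Acad. Sci. USA} {\bf 48} (1962), 1918--1922.

\bibitem{FF} A. M. Fink and P. O. Frederickson, Ultimate boundedness does not imply almost periodicity, {\em J. Differential Equations} {\bf 9} (1971), 280--284.

\bibitem{HM} K. H. Hofmann and S. A. Morris, {\em The Structure of Compact Groups}, de Gruyter, Berlin, 1998.

\bibitem{JZ} J. Jiang and X.-Q. Zhao, Convergence in monotone and uniformly stable skew-product semiflows with applications, {\em J. Reine Angew. Math.} {\bf 589} (2005), 21--55.

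\bibitem{LZ} B. M. Levitan and V. V. Zhikov, {\em Almost Periodic Functions and Differential Equations}, Cambridge Univ. Press, 1982.

\bibitem{LS} W. L\"uck and W. Steimle, Non-connective $K$- and Nil-spectra of additive categories, in: {\em An Alpine Expedition through Algebraic Topology}, Contemp. Math. 617, Amer. Math. Soc., 2014; arXiv:1303.1272.

\bibitem{Nad} S. B. Nadler, {\em Continuum Theory: An Introduction}, Marcel Dekker, New York, 1992.

\bibitem{NOS} S. Novo, R. Obaya and A. M. Sanz, Stability and extensibility results for abstract skew-product semiflows, {\em J. Differential Equations} {\bf 235} (2007), 623--646.

\bibitem{Oli75} R. Oliver, Fixed-point sets of group actions on finite acyclic complexes, {\em Comment. Math. Helv.} {\bf 50} (1975), 155--177.

\bibitem{Oli79} R. Oliver, Weight systems for $SO(3)$-actions, {\em Ann. of Math.} {\bf 110} (1979), 227--241.

\bibitem{SS} R. J. Sacker and G. R. Sell, Lifting properties in skew-product flows with applications to differential equations, {\em Mem. Amer. Math. Soc.} {\bf 11} (1977), no. 190.

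\bibitem{SY} W. Shen and Y. Yi, Almost automorphic and almost periodic dynamics in skew-product semiflows, {\em Mem. Amer. Math. Soc.} {\bf 136} (1998), no. 647.

\bibitem{Thom} R. Thom, Espaces fibr\'es en sph\`eres et carr\'es de Steenrod, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 69} (1952), 109--182.

\bibitem{Tits} J. Tits, Normalisateurs de tores. I. Groupes de Coxeter \'etendus, {\em J. Algebra} {\bf 4} (1966), 96--116.

\bibitem{Ves} M. Vesel\'y, Almost periodic skew-symmetric differential systems, {\em Electron. J. Qual. Theory Differ. Equ.} (2012).

\bibitem{Wu} W.-T. Wu, {\em A Theory of Imbedding, Immersion, and Isotopy of Polytopes in a Euclidean Space}, Science Press, Peking, 1965.

\bibitem{Zhi69} V. V. Zhikov, On the problem of existence of almost periodic solutions of differential and operator equations, {\em Nauchn. Trudy VVPI, Matematika} {\bf 8} (1969), 94--188 (in Russian).

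\bibitem{Zhi73} V. V. Zhikov, Monotonicity in the theory of almost periodic solutions of nonlinear operator equations, {\em Math. USSR-Sb.} {\bf 19} (1973), 209--223.

\end{thebibliography}

\end{document}
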